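\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}\newcommand{\CC}{\mathbf C}
\newcommand{\TT}{\mathbf T}\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Prime points on cubic hypersurfaces]{The local--global principle for
prime points on singular cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integral cubic polynomial in $n$ variables whose cubic part is
irreducible and has sufficiently many essential variables. Under the usual
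local conditions, we show that $f$ has $\gg B^{n-3}(\log B)^{-n}$ zeros whose
coordinates are primes not exceeding $B$, unless $f$ depends on only boundedly
many variables along some rational hyperplane. The exception cannot be
removed. No assumption is made on the singular locus or on the $h$-invariant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\in\ZZ[x_1,\dots,x_n]$ be a polynomial of degree $3$, with homogeneous
cubic part $C$. This article concerns the solubility of $f=0$ in primes, and
the size of
\[
 N(f,B)=\#\{x\in[1,B]^n: f(x)=0 \text{ and } x_1,\dots,x_n\text{ are prime}\}.
\]
We say that $f$ \emph{satisfies the local conditions} if $C$ has a
non-singular zero in $(0,1)^n$ and $f$ has a non-singular zero in
$(\ZZ_p^\times)^n$ for every prime $p$. The problem is to decide when these
conditions produce prime solutions.

For quadratic equations it is enough to have many variables. Zhao \cite{Z}
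proved a local--global principle in primes for every non-degenerate indefinite
quadratic form in at least nine variables, following work of Liu \cite{L}.
Many variables are also enough for the integer zeros of a cubic form, whatever
its singularities; see for example Heath-Brown \cite{HB}. Br\"udern, Dietmann,
Liu and Wooley \cite{BDLW} showed that any form of odd degree in enough
variables has zeros whose coordinates are bounded multiples of primes, and
Bernert and Hochfilzer \cite{BH} showed that $33$ variables suffice for cubic
forms.

The general theorems on genuine prime solutions of cubic equations all
restrict the singularities. The \emph{Birch rank} $\mathfrak B(C)$ is the
codimension in $\CC^n$ of the variety $\nabla C=0$. The following result is
due to Cook and Magyar \cite[Theorem 1]{CM}. For the positivity of the main
term, and the passage from prime powers to primes, see also Yamagishi
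\cite[Theorem 1.2 and the remarks following it]{Y}.

\begin{theorem}[Cook--Magyar]\label{thm:CM}
There is an absolute constant $\chi$ such that
$N(f,B)\asymp B^{n-3}(\log B)^{-n}$ for large $B$ whenever
$\mathfrak B(C)\geq\chi$ and $f$ satisfies the local conditions.
\end{theorem}

Liu and Zhao \cite{LZ} obtained an explicit version for non-singular forms.
Xiao and Yamagishi \cite{XY} replaced the Birch rank by the
\emph{$h$-invariant} $h(C)$, the least $h$ for which
$C=L_1Q_1+\dots+L_hQ_h$ with rational linear forms $L_i$ and rational
quadratic forms $Q_i$. These results say nothing about a form such as
$x_1Q_1+x_2Q_2$, which has $h\leq2$ and $\mathfrak B\leq4$ however many
variables it involves.

We consider whether the rank hypothesis can be replaced by a hypothesis on the
number of variables alone. The \emph{order} of a rational polynomial, or its
number of essential variables, is the least $m$ such that it is a polynomial
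in $m$ rational linear forms. Our main result shows that the replacement is
possible outside a single explicit family.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let
$f\in\ZZ[x_1,\dots,x_n]$ be a cubic polynomial whose cubic part is irreducible
over $\QQ$ and has order at least $n_0$. Suppose that $f$ cannot be written
over $\QQ$ as
\begin{equation}\label{eq:exc}
 f=\ell q+g,\qquad \deg\ell=1,\quad\deg q\leq2,
\end{equation}
with $g$ of order less than $n_0$. If $f$ satisfies the local conditions, then
for large $B$ we have
\[
 N(f,B)\gg B^{n-3}(\log B)^{-n}.
\]
\end{theorem}

By Theorem~\ref{thm:CM}, this order of magnitude cannot be improved in
general. For forms, the hypotheses combine into one.

\begin{corollary}\label{cor}
Let $C$ be an integral cubic form whose restriction to every rational linear
hyperplane has order at least $n_0$. If $C$ satisfies the local conditions,
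then $N(C,B)\gg B^{n-3}(\log B)^{-n}$ for large $B$.
\end{corollary}

Indeed, such a form is irreducible and has order at least $n_0$, and one
excludes \eqref{eq:exc} by comparing cubic parts. The corollary applies to
$x_1Q_1+x_2Q_2$ as soon as every non-trivial rational combination of $Q_1$ and
$Q_2$ has sufficiently large rank.

The local--global principle does fail within the family \eqref{eq:exc}. Let
$6\mid n$ and consider
\[
 C=x_1(x_2^2+\dots+x_n^2)-x_2^3,
\]
which is irreducible of order $n$. For each $p$ there are units
$x_2,\dots,x_n\in\ZZ_p$ whose sum of squares is a unit. Solving for $x_1$,
here and over $\RR$, shows that $C$ satisfies the local conditions. But a
prime zero would have $x_1=x_2$, and hence $x_3^2+\dots+x_n^2=0$. The family
also contains binary problems. When $n\equiv3\bmod 6$, the equation
\[
 (x_1-x_2)(x_3^2+\dots+x_n^2)=2x_1^3
\]
satisfies the local conditions, and every prime solution has
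$x_1-x_2\in\{1,2\}$. If it has infinitely many prime solutions, then the twin
prime conjecture holds.

We do not classify the soluble members of \eqref{eq:exc}. The value of $n_0$
given by the proof is enormous, and we have not tried to compute it.

\subsection*{Notation}
We write $\TT=\RR/\ZZ$ and $e(t)=e^{2\pi it}$. For a vector, $|\cdot|$ is the
maximum norm and $\|\cdot\|$ is the distance to the nearest integer vector in
that norm. Throughout, $B\geq2$ is an integer and $\LL=\log B$. We put
$\vartheta(v)=\log v$ if $v$ is prime and $\vartheta(v)=0$ otherwise. For
index sets $X$ and $Y$, we write $x_X=(x_i)_{i\in X}$, and $M[X,Y]$ is the
corresponding submatrix of a matrix $M$. Implied constants may depend on the
polynomials, weights and neighbourhoods under discussion, and on $\varepsilon$.

\section{Overview of the proof}

Most of the article is devoted to the following result, which treats
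polynomials with bounded $h$-invariant and also locates the solutions.

\begin{theorem}\label{thm:small}
For each $h$ there is an integer $n_1(h)$ with the following property. Let
$f$ be an integral cubic polynomial satisfying the local conditions. Suppose
that its cubic part $C$ is irreducible, has order at least $n_1(h)$, and
satisfies $h(C)\leq h$. Suppose also that $f$ has no expression
\eqref{eq:exc} with $g$ of order less than $n_1(h)$. Let
$\mathcal U\subset(0,1)^n$ be an open set containing a non-singular zero of
$C$. Then for large $B$, the polynomial $f$ has $\gg B^{n-3}\LL^{-n}$ prime
zeros in $B\mathcal U$.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:CM} we may assume that $\mathfrak B(C)<\chi$, where we
take $\chi$ to be an integer. Let $\bar h$ be the $h$-invariant of $C$ over
$\overline\QQ$. Kazhdan, Lampert and Polishchuk \cite[Theorem 1.4]{KLP} proved
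that $\bar h\leq2\mathfrak B(C)$, and Kazhdan and Polishchuk \cite{KP} proved
that $h(C)\leq3\bar h$. Hence $h(C)\leq6\chi$, and we may take
$n_0=n_1(6\chi)$.
\end{proof}

\subsection{The fibration}
When $h(C)$ is small, fixing a few linear forms lowers the degree of $f$.
Watson \cite{W} used this to find integer solutions. Kumaraswamy and Rome
\cite{KR} used it to obtain lower bounds, by counting on the fibres uniformly
and selecting soluble fibres with Ekedahl's sieve \cite{E}.

Two difficulties arise for primes. Linear changes of variables are no longer
available, and a typical fibre is a quadric whose coefficients are as large as
the primes we seek. We therefore fix the values of some quadratic forms as
well. In Section~\ref{sec:prelim} we find a bounded set of indices $I$ and a
bounded system $\Psi$ of quadratic and linear forms, each combination of which
is spread over many coordinates, such that a multiple of $f$ is equal to
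\begin{equation}\label{eq:G}
 G(w,z)=\sum_{j=1}^r\ell_j(w)z_j+g(w),\qquad w=(u,y).
\end{equation}
Here $u=x_I$, while $z$ and $y$ are the values of the quadratic and the linear
forms in $\Psi$. The $\ell_j$ have degree at most $1$ and $g$ has degree at
most $3$.

On the hypersurface $G=0$, the projection $\pi:(w,z)\mapsto w$ has linear
fibres. If the $\ell_j$ are all proportional, then $f$ is of the shape
\eqref{eq:exc}. Otherwise two of them are almost coprime for many $w$, and in
Section~\ref{sec:fibres} we deduce that $G$ has many integer zeros with $u$
prime. To lift such a zero we must solve $\Psi(u,v)=(z,y)$ in primes $v$. This
system has fixed coefficients. In Section~\ref{sec:count} we prove an
asymptotic formula for it that is uniform in $u$, $y$ and $z$. These steps are
combined in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Regular systems}
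The \emph{off-diagonal rank} of a quadratic form with Hessian matrix $M$ is
the maximum of $\rank M[X,Y]$ over disjoint sets $X,Y\subset\{1,\dots,n\}$.
This notion is used by Liu \cite{L}, Keil \cite{K} and Zhao \cite{Z}. It is
subadditive, and it is unchanged on adding a diagonal form.

\begin{definition}
A \emph{system} consists of a set $I\subset\{1,\dots,n\}$ and a tuple
\[
 \Psi=(A_1,\dots,A_a;\,D_1,\dots,D_b;\,L_1,\dots,L_c)
\]
of integral forms, where the $A_j$ are quadratic, the $D_j$ are diagonal
quadratic and the $L_j$ are linear. Its \emph{size} is $s=a+b+c+|I|$. Put
$H=400s^6$. The system is \emph{regular} if
\begin{enumerate}
\item every non-trivial complex combination of the $A_j$ has off-diagonal rank
at least $H$;
\item every non-trivial complex combination of the $D_j$ has at least $H$
non-zero coefficients, and the same holds for the $L_j$.
\end{enumerate}
The system \emph{generates} the linear forms in the $\QQ$-span of the $L_j$
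and the $x_i$ with $i\in I$. It generates the quadratic forms in the
$\QQ$-span of the $A_j$, the $D_j$ and the products of two generated linear
forms.
\end{definition}

The next lemma is a variant of the regularisation procedure of Schmidt
\cite{S} and Cook and Magyar \cite[Proposition 1]{CM}.

\begin{lemma}\label{lem:reg}
For each $d$ there is an $s_0(d)$ such that any $d$ rational quadratic forms
and $d$ rational linear forms are generated by a regular system of size at
most $s_0(d)$.
\end{lemma}

\begin{proof}
Start with integral multiples of the given forms as the $A_j$ and the $L_j$,
with $b=0$ and $I=\emptyset$. We modify the system until it is regular. At
each step, every form that was generated remains so.

Suppose that (1) fails for a vector of coefficients $\lambda\in\CC^a$. The
span of the conjugates of $\lambda$ under $\operatorname{Aut}(\CC)$ is defined
over $\QQ$, and it is spanned by at most $a$ of them. By subadditivity, some
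non-trivial rational combination $\frac12x^TMx$ of the $A_j$ has off-diagonal
rank $k<aH$. Choose disjoint $X,Y$ of size $k$ with $M[X,Y]$ invertible. For
distinct $i,j\notin X\cup Y$ the matrix $M[X\cup\{i\},Y\cup\{j\}]$ is
singular, and so
\[
 M_{ij}=M[i,Y]\,M[X,Y]^{-1}M[X,j].
\]
Thus, after subtracting $k$ products of rational linear forms from
$\frac12x^TMx$, every remaining cross term involves an index in $X\cup Y$. It
follows that $\frac12x^TMx$ is the sum of a diagonal form and $3k$ products of
linear forms. We adjoin integral multiples of this diagonal form and of these
$6k$ linear forms, and delete one $A_j$ that occurs in the combination.

If (2) fails, then it fails for a rational combination, since the vanishing of
given coefficients is a rational linear condition. We adjoin to $I$ the fewer
than $H$ indices occurring in this combination, and delete one $D_j$ or $L_j$
that occurs in it.

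Each step replaces $s$ by at most $s+6sH$. At most $d$ steps delete an $A_j$,
and at most $d$ delete a $D_j$. A run of consecutive steps deleting an $L_j$
is no longer than the size of the system at its start. Hence the process
stops, with size bounded in terms of $d$.
\end{proof}

For the rest of this section, and in Section~\ref{sec:count}, we fix a regular
system of size $s\geq1$. We write $x=(u,v)$ with $u=x_I$, and put
\[
 N=n-|I|,\quad R=a+b+c,\quad\kappa=2a+2b+c,\quad m=4s+12,\quad K=6ms^2.
\]

\begin{lemma}\label{lem:jac}
The variety $\mathcal V\subset\CC^n$ on which the matrix
$\partial\Psi/\partial v$ has rank less than $R$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Let $\lambda\in\CC^R$ be non-zero. If $\lambda\cdot\Psi$ involves only the
$L_j$, then $\nabla_v(\lambda\cdot\Psi)$ is a non-zero constant, as $H>|I|$.
Otherwise the Hessian of $\lambda\cdot\Psi$ has rank at least $H$, and the
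equations $\nabla_v(\lambda\cdot\Psi)=0$ define a set of codimension at least
$H-|I|$. Taking the union over $\lambda\in\mathbf P^{R-1}$, we find that
$\mathcal V$ has codimension at least $H-s+1$.
\end{proof}

We next select the variables in which we will look for cancellation. A
\emph{$D$-block} is a set of $b$ indices on which the coefficient matrix of
$D_1,\dots,D_b$ is invertible. An \emph{$L$-block} is a set of $c$ indices
with the same property for $L_1,\dots,L_c$. Blocks may be empty.

\begin{lemma}\label{lem:blocks}
There are pairwise disjoint sets $X,Y,Z$, all disjoint from $I$, with the
following properties.
\begin{enumerate}
\item The set $Z$ is a disjoint union of $m$ $D$-blocks and $m$ $L$-blocks. In
particular, $|Z|\leq ms$.
\item Let $M_j$ be the $X\times Y$ submatrix of the Hessian of $A_j$. There
are an integer $\Delta\geq1$ and vectors $h_\mu\in\ZZ^X$ and
$k_{j,\nu}\in\ZZ^Y$ such that
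\[
 h_\mu^TM_i\,k_{j,\nu}=\Delta\,\delta_{ij}\delta_{\mu\nu}
 \qquad(1\leq i,j\leq a,\ 1\leq\mu,\nu\leq K).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=sK$, and note that $s+ms+2s^2\rho<H$. The $D_j$ remain linearly
independent when fewer than $H$ variables are set to zero, and so do the
$L_j$. We may therefore choose the blocks one after another.

For (2), assume that $a\geq1$ and start with $X=Y=\emptyset$. Let
$V\subset\CC^a$ be spanned by those $\lambda$ for which $\sum\lambda_jM_j$ has
rank less than $\rho$. Every element of $V$ gives a matrix of rank less than
$a\rho$. Suppose that $0\neq\lambda\in V$. Deleting an index lowers the
off-diagonal rank by at most one. So there are disjoint sets $X',Y'$ of unused
indices, each of size $a\rho$, for which the $X'\times Y'$ submatrix of the
Hessian of $\sum\lambda_jA_j$ is invertible. Adjoin them to $X$ and $Y$. The
new space $V$ lies in the old one and does not contain $\lambda$. After at
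most $a$ steps we have $V=0$.

We now choose $h_1,\dots,h_K$ in turn, so that the row vectors $h_\mu^TM_i$
are linearly independent. At each stage, those already obtained span a space
$V'$ of dimension at most $a(K-1)$. For a fixed $\lambda\neq0$, the condition
$h^T\sum\lambda_jM_j\in V'$ has codimension at least $\rho-a(K-1)\geq a$ in
$h$. The union over $\lambda\in\mathbf P^{a-1}$ is a proper subvariety, and we
take an integer vector outside it. Finally, the $k_{j,\nu}$ are obtained from
a dual family of rational vectors by clearing denominators.
\end{proof}

\subsection{Exponential sums}
For $\alpha\in\TT^j$ define
\[
 P(\alpha)=\min_{q\geq1}\,(q+B^2\|q\alpha\|),
\]
with $P=1$ if $j=0$. Summing over $q\leq P_0$ shows that
\begin{equation}\label{eq:meas}
 \operatorname{meas}\{\alpha\in\TT^j:P(\alpha)\leq P_0\}\ll P_0^{j+1}B^{-2j}.
\end{equation}
For $\sigma\in\TT$, Dirichlet's theorem gives $P(\sigma)\leq2B$. It also gives
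a reduced fraction with denominator $q\leq2B^2/P(\sigma)$ that approximates
$\sigma$ to within $P(\sigma)/(2qB^2)$. The definition of $P$ then forces
$q\geq P(\sigma)/2$. Splitting the range of summation into intervals of length
$q$ in the usual way, we get
\begin{equation}\label{eq:min}
 \sum_{|h|\leq B}\min(B,\|\sigma h\|^{-1})
 \ll\Big(\frac Bq+1\Big)(B+q\log2q)\ll\frac{B^2\LL}{P(\sigma)}.
\end{equation}

\begin{lemma}\label{lem:bil}
Write $M(\alpha)=\sum\alpha_jM_j$. If $\phi$ and $\psi$ are bounded by $1$ and
supported in $[0,B]^X$ and $[0,B]^Y$, then for $\alpha\in\TT^a$ we have
\[
 \sum_{\xi\in\ZZ^X}\sum_{\xi'\in\ZZ^Y}\phi(\xi)\psi(\xi')e(\xi^TM(\alpha)\xi')
 \ll B^{|X|+|Y|}\LL^{K}P(\alpha)^{-3ms}.
\]
For $\alpha\in\RR^a$, the corresponding integral over
$[0,1]^X\times[0,1]^Y$ is $O((1+|\alpha|)^{-3ms})$.
\end{lemma}

\begin{proof}
We may assume that $a\geq1$. Fix $j$. Replace $\xi$ by
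$\xi+\sum_\mu t_\mu h_\mu$ and $\xi'$ by $\xi'+\sum_\nu t'_\nu k_{j,\nu}$, and
average over $t,t'\in\{1,\dots,B\}^K$. There are $O(B^{|X|+|Y|})$ relevant
pairs $(\xi,\xi')$. By Lemma~\ref{lem:blocks}, for each pair the sum over $t$
and $t'$ is a bilinear form with coefficients bounded by $1$ and kernel
$\prod_\mu e(\Delta\alpha_jt_\mu t'_\mu)$.

This kernel is the $K$th tensor power of a $B\times B$ matrix $J$. Bounding
the row sums of $JJ^*$ by \eqref{eq:min}, we see that $J$ has operator norm
$O(B\LL^{1/2}P(\Delta\alpha_j)^{-1/2})$. The sum in the lemma is therefore
\[
 \ll B^{|X|+|Y|}\LL^{K/2}P(\Delta\alpha_j)^{-K/2}.
\]
Multiplying denominators gives $P(\alpha)\ll\prod_jP(\Delta\alpha_j)$. So we
can choose $j$ with $P(\Delta\alpha_j)\gg P(\alpha)^{1/s}$, and the first
claim follows because $K/(2s)=3ms$.

For the integral we use shifts $t,t'\in[0,1]^K$. By Plancherel's theorem, the
kernel $e(\sigma tt')$ has norm at most $\min(1,|\sigma|^{-1/2})$ on
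$L^2[0,1]$, and the same argument applies.
\end{proof}

We will use the classical estimate of Vinogradov and Hua
\cite[Theorem 10]{Hua} in the following form. Let $k\in\{1,2\}$ and $E>0$.
There is an $E'$ such that, if $B$ is large and
\[
 \Big|\sum_{v\leq t}\vartheta(v)e(\sigma_kv^k+\dots+\sigma_1v)\Big|\geq B\LL^{-E}
\]
for some $t\leq B$, then $\|q\sigma_k\|\leq\LL^{E'}B^{-k}$ for some
$1\leq q\leq\LL^{E'}$.

\begin{lemma}\label{lem:vin}
Let $\omega$ be a fixed smooth function on $[0,1]$. For each $E>0$ there is an
$E'$ with the following property. Suppose that $B$ is large, that $t\leq B$
and $q\leq\LL^E$, and that
\[
 \Big|\sum_{\substack{v\leq t\\v\equiv v_0\bmod q}}
 \vartheta(v)\omega(v/B)e(\sigma_2v^2+\sigma_1v)\Big|\geq B\LL^{-E}.
\]
Then some $1\leq q'\leq\LL^{E'}$ satisfies
$\|q'\sigma_k\|\leq\LL^{E'}B^{-k}$ for both $k=1$ and $k=2$.
\end{lemma}

\begin{proof}
Remove $\omega$ by partial summation, and remove the congruence with additive
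characters. The case $k=2$ above gives $\sigma_2=a_0/q_0+\eta$ with
$q_0+B^2|\eta|\leq\LL^{O_E(1)}$. Now remove $e(\eta v^2)$ by partial
summation, and expand $e(a_0v^2/q_0)$ in additive characters modulo $q_0$.
This loses a factor $\LL^{O_E(1)}$. It leaves a linear phase with coefficient
$\sigma_1+j/(qq_0)$ for some integer $j$, to which we apply the case $k=1$.
\end{proof}

\section{Solubility of fibres of $\pi$}\label{sec:fibres}

Let $G$ be an integral polynomial of the shape \eqref{eq:G}, with
$w=(u,y)\in\ZZ^k$ and $u\in\ZZ^I$. Let $\ell_j^0$ be the linear part of
$\ell_j$, let $g^0$ be the cubic part of $g$, and put
$G^0=\sum\ell_j^0z_j+g^0$. The following result is an analogue, with some
coordinates prime, of the sieve for linear fibres in \cite[Section 4]{KR}.

\begin{proposition}\label{prop:fibres}
Suppose that $\ell_1^0\neq0$, and that the polynomials $\ell_1,\ell_2$ are
linearly independent. Let $p_0$ be sufficiently large in terms of $G$. Suppose
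that we are given
\begin{enumerate}
\item for each $p\leq p_0$, a neighbourhood $U_p$ of a zero
$(w_p,z_p)\in\ZZ_p^{k+r}$ of $G$, with $u_p\in(\ZZ_p^\times)^I$ and
$\ell_1(w_p)\neq0$;
\item a neighbourhood $U_\infty$ of a real zero $(w_\infty,z_\infty)$ of
$G^0$, with $u_\infty\in(0,1)^I$ and $\ell^0_1(w_\infty)\neq0$.
\end{enumerate}
Then for large $B$ there are $\gg B^{k+2r-3}\LL^{-|I|}$ integer zeros $(w,z)$
of $G$ such that $u$ has prime coordinates, $(w,z)\in U_p$ for all
$p\leq p_0$, and $(w/B,z/B^2)\in U_\infty$.
\end{proposition}

\begin{proof}
Choose an integer $j_0$ so large that, for all $p\leq p_0$, we have
$p^{j_0}\nmid\ell_1(w_p)$ and $U_p$ contains the class of $(w_p,z_p)$ modulo
$p^{j_0}$. Put $T=\prod_{p\leq p_0}p^{j_0}$. Take an integer vector
$(w^*,z^*)$ congruent to $(w_p,z_p)$ modulo $p^{2j_0}$ for all $p\leq p_0$.
Then $T^2\mid G(w^*,z^*)$.

Fix a small $\delta>0$. Let $\mathcal W$ be the set of
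$w\equiv w^*\bmod T^2$ with $|w/B-w_\infty|\leq\delta$ for which $u$ has prime
coordinates. The prime number theorem for progressions gives
$\#\mathcal W\asymp B^k\LL^{-|I|}$. Moreover $|\ell_1(w)|\asymp B$ on
$\mathcal W$. Call $w\in\mathcal W$ \emph{good} if no prime $p>p_0$ divides
both $\ell_1(w)$ and $\ell_2(w)$. We claim that at least a third of
$\mathcal W$ is good.

If $\ell_1^0$ and $\ell_2^0$ are dependent, then an integer combination of
$\ell_1$ and $\ell_2$ is a non-zero constant, and every $w$ is good. Otherwise
their coefficient matrix has a non-zero $2\times2$ minor. We may assume that
$p_0$ exceeds both its absolute value and $2^{k+1}$. Each $p>p_0$ then removes
$p^{k-2}$ classes modulo $p$. Let $p_1$ be a large constant. There are three
ranges to consider.
\begin{itemize}
\item As $B\to\infty$, a fixed prime $p>p_0$ removes a proportion at most
$p^{k-2}(p-1)^{-k}+o(1)\leq2^kp^{-2}+o(1)$ of $\mathcal W$. So the primes
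$p_0<p\leq p_1$ remove a proportion at most $\frac12+o(1)$.
\item By the Brun--Titchmarsh inequality, a prime $p_1<p\leq B^{1/2}$ removes
$O(p^{-2}B^k\LL^{-|I|})$ vectors. The total is $O(\#\mathcal W/p_1)$.
\item A prime $p>B^{1/2}$ that divides some $\ell_1(w)$ satisfies $p\ll B$. It
removes $O(B^{k-2}(B/p+1)^2)=O(B^kp^{-2})$ vectors. The total is
$O(B^{k-1/2})$.
\end{itemize}
The claim follows on taking $p_1$ large.

Now fix a good $w$. By the choice of $j_0$, the number
$\gcd(\ell_1(w),\ell_2(w))$ divides $T$. For each $j\geq3$, choose
$z_j\equiv z_j^*\bmod T^2$ with $|z_j/B^2-z_{\infty,j}|\leq\delta$. This can
be done in $\gg B^{2r-4}$ ways. Write $z_i=z_i^*+Tz_i'$ for $i=1,2$. The
equation $G=0$ becomes
\[
 \ell_1(w)z_1'+\ell_2(w)z_2'=-T^{-1}G(w,z_1^*,z_2^*,z_3,\dots,z_r).
\]
The right side is a multiple of $T$. Hence there is an integer solution $z_1'$
for every $z_2'$ in a certain residue class modulo $|\ell_1(w)|$. This gives
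$\gg B$ solutions with $|z_2/B^2-z_{\infty,2}|\leq\delta$. Since
$\ell_1^0(w_\infty)\neq0$, solving $G=0$ for $z_1$ shows that
$z_1/B^2=z_{\infty,1}+O(\delta+B^{-1})$. So $(w/B,z/B^2)\in U_\infty$ if
$\delta$ is small enough. Summing over the good $w$ completes the proof.
\end{proof}

\section{Counting prime solutions to linear and quadratic equations}
\label{sec:count}

We return to the regular system fixed in Section~\ref{sec:prelim}. Let
$\omega(v)=\prod_{i\notin I}\omega_i(v_i)$, where each $\omega_i$ is smooth,
non-negative and compactly supported in $(0,1)$. Write
$\vartheta(v)=\prod\vartheta(v_i)$. For $u\in\ZZ^I$ and $t\in\ZZ^R$, set
\[
 \mathcal N(u,t)=\sum_{\Psi(u,v)=t}\vartheta(v)\omega(v/B).
\]
Let $e_j\in\{1,2\}$ be the degree of the $j$th form in $\Psi$, and put
$t_B=(t_jB^{-e_j})_j$.

\begin{proposition}\label{prop:count}
Uniformly for $|u|\leq B$ and $t\in\ZZ^R$, we have
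\[
 \mathcal N(u,t)=B^{N-\kappa}\Big(\sigma_\infty(u/B,t_B)\prod_p\sigma_p(u,t)
 +O(\LL^{-1})\Big).
\]
The local factors have the following properties.
\begin{enumerate}
\item The function $\sigma_p$ is continuous and non-negative on
$\ZZ_p^I\times\ZZ_p^R$, and $\sigma_p=1+O(p^{-2})$ uniformly. If
$x=(u,v)\in(\ZZ_p^\times)^n$ is not on $\mathcal V$, then
$\sigma_p(u,\Psi(x))>0$.
\item The function $\sigma_\infty$ is continuous and non-negative on
$[-1,1]^I\times\RR^R$. If $x=(u,v)\in(0,1)^n$ is not on $\mathcal V$ and
$\omega(v)>0$, then $\sigma_\infty(u,\Psi(x))>0$.
\end{enumerate}
\end{proposition}

Write $\gamma=(\alpha,\beta,\theta)$ for the frequencies attached to the
$A_j$, the $D_j$ and the $L_j$ respectively. Then
\[
 \mathcal N(u,t)=\int_{\TT^R}S(\gamma)e(-\gamma\cdot t)\,d\gamma,\qquad
 S(\gamma)=\sum_v\vartheta(v)\omega(v/B)e(\gamma\cdot\Psi(u,v)).
\]
We define integral linear forms $d_i$ and $l_i$ by
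\[
 \beta\cdot D(x)+\theta\cdot L(x)=\sum_{i=1}^n\big(d_i(\beta)x_i^2+l_i(\theta)x_i\big).
\]
Let $X,Y,Z$ be as in Lemma~\ref{lem:blocks}. We will use partial summation in
the following form. If $F$ is smooth on $[0,B]^Z$, then
\begin{equation}\label{eq:ps}
 F(\xi)=\sum_{Z'\subset Z}(-1)^{|Z'|}\int_{\prod_{i\in Z'}[\xi_i,B]}
 \partial_{Z'}F(\tau)\,d\tau_{Z'},
\end{equation}
where $\partial_{Z'}=\prod_{i\in Z'}\partial_i$ and $\tau_i=B$ for
$i\notin Z'$.

\subsection{Complete sums and integrals}
For $\gamma\in(\QQ/\ZZ)^R$ of exact order $q$, put
\[
 S^*(\gamma;u)=\varphi(q)^{-N}\sum_{v\in((\ZZ/q\ZZ)^\times)^N}e(\gamma\cdot\Psi(u,v)).
\]
For $\gamma\in\RR^R$ and $u\in[-1,1]^I$, put
$\mathcal I(\gamma;u)=\int\omega(v)e(\gamma\cdot\Psi(u,v))\,dv$.

\begin{lemma}\label{lem:decay}
Uniformly in $u$, we have $S^*(\gamma;u)\ll q^{-R-2}$ and
$\mathcal I(\gamma;u)\ll(1+|\gamma|)^{-R-2}$.
\end{lemma}

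\begin{proof}
Assume that $q\geq2$, and let $q_1$ be the order of $\alpha$. Fix the
variables outside $X\cup Y$ and apply Lemma~\ref{lem:bil} with $q$ in place of
$B$. In this case $P(\alpha)=q_1$, and so
\begin{equation}\label{eq:c1}
 S^*(\gamma;u)\ll q^\varepsilon q_1^{-3ms}.
\end{equation}

For a second bound, fix the variables outside $Z$, and fix $x_Z$ modulo $q_1$.
Then $e(\alpha\cdot A)$ is constant, and the sum factors over $i\in Z$. Recall
that
\[
 \sum_{v\in(\ZZ/q'\ZZ)^\times}e(\sigma_2v^2+\sigma_1v)\ll q'^{\,1/2+\varepsilon}
\]
if $(\sigma_2,\sigma_1)$ has exact order $q'$. This follows from
multiplicativity and the bound for quadratic Gauss sums. Let $r_i$ be the
order of $(d_i(\beta),l_i(\theta))$. Detecting the congruence modulo $q_1$ by
additive characters lowers this order by a factor of at most $q_1$. The $i$th
factor is therefore $O(q^{1+\varepsilon}(q_1/r_i)^{1/2})$.

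If $Z'$ is the union of a $D$-block and an $L$-block, then inverting the two
coefficient matrices shows that $q\ll q_1\prod_{i\in Z'}r_i$. There are $m$
disjoint sets of this kind in $Z$. Summing over the classes of $x_Z$, we get
\begin{equation}\label{eq:c2}
 S^*(\gamma;u)\ll q^\varepsilon q_1^{3|Z|/2}(q/q_1)^{-m/2}
 \ll q^{\varepsilon-m/2}q_1^{3ms}.
\end{equation}
The geometric mean of \eqref{eq:c1} and \eqref{eq:c2} is
$O(q^{\varepsilon-m/4})$. This suffices, since $m/4\geq R+3$.

For the integral, Lemma~\ref{lem:bil} gives the bound
$O((1+|\alpha|)^{-3ms})$. Alternatively, fix the variables outside $Z$ and
apply \eqref{eq:ps} on $[0,1]^Z$ to $e(\alpha\cdot A)$. This separates the
variables at the cost of a factor $O((1+|\alpha|)^{|Z|})$. By van der Corput's
estimate, the resulting integral over $x_i$ is
$O((1+|d_i(\beta)|+|l_i(\theta)|)^{-1/2})$. Hence
\[
 \mathcal I(\gamma;u)\ll(1+|\alpha|)^{|Z|}(1+|\beta|+|\theta|)^{-m/2}
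 \ll(1+|\alpha|)^{3ms}(1+|\gamma|)^{-m/2}.
\]
We again take the geometric mean of the two bounds.
\end{proof}

\subsection{The minor arcs}
Let $\mathfrak M(E)$ be the set of points $\gamma'+\eta\in\TT^R$, where
$\gamma'$ has order at most $\LL^E$ and $|\eta_j|\leq\LL^EB^{-e_j}$ for all
$j$.

\begin{lemma}\label{lem:minor}
If $E$ is sufficiently large, then uniformly for $|u|\leq B$ we have
\[
 \int_{\TT^R\setminus\mathfrak M(E)}|S(\gamma)|\,d\gamma\ll B^{N-\kappa}\LL^{-1}.
\]
\end{lemma}

\begin{proof}
In this proof, exponents written $O(1)$ depend only on the system.

\emph{Separating the variables in $Z$.} Put $P=P(\alpha)$. Write
$\alpha=\alpha'+\eta$, where $q\alpha'=0$ for some $1\leq q\leq P$ and
$|\eta|\leq PB^{-2}$. Fix the variables outside $X\cup Y\cup Z$, and fix a
class $x_Z\equiv\xi\bmod q$. Let $F(x_Z)$ be the sum over $x_X$ and $x_Y$ of
\[
 e(\alpha'\cdot A|_{x_Z=\xi})\,e(\eta\cdot A)
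 \prod_{i\in X\cup Y}\vartheta(x_i)\omega_i(x_i/B)
 e(d_i(\beta)x_i^2+l_i(\theta)x_i).
\]
This is a smooth function of $x_Z\in[0,B]^Z$. Applying $\partial_{Z'}$
multiplies the summand by a polynomial in $x_X/B$ and $x_Y/B$. This polynomial
has $O(1)$ monomials, with coefficients $O((P/B)^{|Z'|})$. Each monomial gives
a bilinear sum with kernel $e(x_X^TM(\alpha)x_Y)$. Lemma~\ref{lem:bil}
therefore yields
\[
 \partial_{Z'}F\ll(P/B)^{|Z'|}B^{|X|+|Y|}\LL^{O(1)}P^{-3ms}.
\]
For $i\in Z$ and $0\leq\tau_i\leq B$, put
\[
 g_i=\sum_{\substack{v\leq\tau_i\\v\equiv\xi_i\bmod q}}
 \vartheta(v)\omega_i(v/B)e(d_i(\beta)v^2+l_i(\theta)v).
\]
We insert \eqref{eq:ps} and sum over the remaining variables. There are at
most $P^{|Z|}$ classes $\xi$, and $2|Z|-3ms\leq-a-2$. We obtain
\begin{equation}\label{eq:point}
 |S(\gamma)|\ll B^{N-|Z|}\LL^{O(1)}P(\alpha)^{-a-2}
 \int\prod_{i\in Z}|g_i|\,d\mu(\xi,\tau).
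\end{equation}
Here $\mu$ is the product of the uniform probability measure on $\xi$ and the
measures $\delta_B+B^{-1}d\tau_i$ on $[0,B]$. It has mass $O(1)$ and does not
depend on $\beta$ or $\theta$.

\emph{A mean value.} Let $Z_1$ and $Z_2$ be disjoint subsets of $Z$, each
consisting of two $D$-blocks and one $L$-block. We claim that
\begin{equation}\label{eq:mean}
 \int_{\TT^{b+c}}\prod_{i\in Z_1\cup Z_2}|g_i|\,d\beta\,d\theta
 \ll B^{2b+c}\LL^{O(1)}.
\end{equation}
By the Cauchy--Schwarz inequality, it is enough to prove this bound with the
integrand $\prod_{i\in Z_1}|g_i|^2$. That integral is a weighted count of
solutions to a system of equations. At the cost of a factor $\LL^{O(1)}$, we
may therefore replace $g_i$ by
$\tilde g_i=\sum_{v\leq B}e(d_i(\beta)v^2+l_i(\theta)v)$.

For $i$ in a $D$-block, Weyl differencing and \eqref{eq:min} give
$|\tilde g_i|^2\ll B^2\LL/P(2d_i(\beta))$. This bound is independent of
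$\theta$. The map $\theta\mapsto(l_i(\theta))_i$ attached to an $L$-block
preserves Haar measure, and so the integral over $\theta$ of the remaining
factors is $B^c$. The maps $\beta\mapsto(2d_i(\beta))_i$ attached to the
$D$-blocks also preserve Haar measure. By Cauchy--Schwarz and \eqref{eq:meas},
the integral over $\beta$ is thus
\[
 \ll\Big(B^4\LL^2\int_\TT P(\sigma)^{-2}\,d\sigma\Big)^b\ll(B^2\LL^3)^b.
\]
This proves \eqref{eq:mean}. Since $|Z_1\cup Z_2|=4b+2c$, it saves a factor
$B^{2b+c}\LL^{-O(1)}$ over the trivial bound.

\emph{Conclusion.} By \eqref{eq:meas}, the integral of $P(\alpha)^{-a-2}$ over
the set $P(\alpha)\geq P_0$ is $O(B^{-2a}/P_0)$ for any $P_0\geq1$. Let
$E_1>0$. We use \eqref{eq:point} and \eqref{eq:mean}, with the bound
$g_i\ll B$ for the other factors. The set on which $P(\alpha)>\LL^{E_1}$ then
contributes
\begin{equation}\label{eq:save}
 \ll B^{N-\kappa}\LL^{O(1)-E_1}.
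\end{equation}

Now suppose that $P(\alpha)\leq\LL^{E_1}$. Let $Z_3$ consist of one further
$D$-block and one further $L$-block. Suppose that, for some $\xi$ and $\tau$,
we have $|g_i|\geq B\LL^{-E_1}$ for every $i\in Z_3$. Lemma~\ref{lem:vin} then
gives rational approximations to all the $d_i(\beta)$ and $l_i(\theta)$ with
$i\in Z_3$. Inverting the two coefficient matrices, we find that
$\gamma\in\mathfrak M(E)$ if $E$ is large in terms of $E_1$.

Outside $\mathfrak M(E)$ we therefore have
$\prod_{i\in Z_3}|g_i|\ll B^{|Z_3|}\LL^{-E_1}$ for all $\xi$ and $\tau$. So
this range also contributes \eqref{eq:save}. The lemma follows on taking $E_1$
large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}
Take $E\geq1$ as in Lemma~\ref{lem:minor}. For large $B$, the boxes making up
$\mathfrak M(E)$ are disjoint, and they have total measure
$O(B^{-\kappa}\LL^{(2R+1)E})$. On each box, the Siegel--Walfisz theorem and
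partial summation give
\[
 S(\gamma'+\eta)=B^NS^*(\gamma';u)\,\mathcal I\big((\eta_jB^{e_j})_j;u/B\big)
 +O\big(B^N\exp(-c_0\sqrt\LL)\big)
\]
for some $c_0>0$, uniformly for $|u|\leq B$. We integrate this, and use
Lemma~\ref{lem:decay} to complete the sum over $\gamma'$ and the integral over
$\eta$. Together with Lemma~\ref{lem:minor} and the Chinese remainder theorem,
this gives the asymptotic formula with
\[
 \sigma_p(u,t)=\sum_{\gamma\in(\QQ_p/\ZZ_p)^R}S^*(\gamma;u)e(-\gamma\cdot t),
 \qquad
 \sigma_\infty(u,t)=\int_{\RR^R}\mathcal I(\gamma;u)e(-\gamma\cdot t)\,d\gamma.
\]
By Lemma~\ref{lem:decay}, both expressions converge absolutely and uniformly.
So they are continuous, and $\sigma_p=1+O(p^{-2})$.

By orthogonality,
\[
 \sigma_p(u,t)=\lim_{j\to\infty}\frac{p^{jR}}{\varphi(p^j)^N}\,
 \#\{v\in((\ZZ/p^j\ZZ)^\times)^N:\Psi(u,v)\equiv t\bmod p^j\}.
\]
This is non-negative. If there is a solution in units at which
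$\partial\Psi/\partial v$ has rank $R$, then Hensel's lemma supplies
$\gg p^{j(N-R)}$ solutions modulo $p^j$, and the limit is positive.

By Fourier inversion, $\sigma_\infty(u,\cdot)$ is the density of the image of
the measure $\omega(v)\,dv$ under $v\mapsto\Psi(u,v)$. It is therefore
non-negative. By the implicit function theorem, it is positive at the image of
any point where $\omega>0$ and this map is a submersion. \qed

\section{Proof of Theorem~\ref{thm:small}}\label{sec:proof}

Take $n_1(h)=s_0(h+1)+1$. Since $h(C)\leq h$, we may write
\[
 f=\sum_{i=1}^hL_i'Q_i+Q_0+L_0'+f(0)
\]
with rational linear forms $L_i'$ and rational quadratic forms $Q_i$. By
Lemma~\ref{lem:reg}, these forms are generated by a regular system of size
$s<n_1(h)$. Put $r=a+b$ and $k=|I|+c$, and define
\[
 w(x)=(x_I,L(x)),\qquad z(x)=(A(x),D(x)).
\]
The $k$ components of $w(x)$ are linearly independent, since $H>|I|$. After
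multiplying $f$ by a positive integer, we have
\[
 f(x)=G(w(x),z(x)),\qquad C(x)=G^0(w(x),z(x)),
\]
where $G$ is an integral polynomial of the shape \eqref{eq:G}.

We first check the hypotheses of Proposition~\ref{prop:fibres} on $G$. If all
the $\ell_j^0$ vanished, then $C$ would have order at most $k<n_1(h)$. So we
may label the coordinates of $z$ in such a way that $\ell_1^0\neq0$. If every
$\ell_j$ were a multiple of $\ell_1$, then $f$ would be of the shape
\eqref{eq:exc} with $g$ of order at most $k$. So we may also assume that
$\ell_1$ and $\ell_2$ are linearly independent.

Next we choose local points. Over $\RR$ or $\QQ_p$, the implicit function
theorem shows that the points of a hypersurface near a non-singular point are
Zariski dense in a component of dimension $n-1$. By Lemma~\ref{lem:jac}, no
such component lies in $\mathcal V$. Since $C$ is irreducible over $\QQ$, the
polynomial $\ell_1(w(x))$ does not divide $f$, and $\ell_1^0(w(x))$ does not
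divide $C$. The local conditions therefore provide
\begin{itemize}
\item for every $p$, a zero $x_p\in(\ZZ_p^\times)^n$ of $f$ that is not on
$\mathcal V$ and has $\ell_1(w(x_p))\neq0$;
\item a zero $x_\infty=(u_\infty,v_\infty)\in\mathcal U$ of $C$ that is not on
$\mathcal V$ and has $\ell_1^0(w(x_\infty))\neq0$.
\end{itemize}
Choose a weight $\omega$ with $\omega(v_\infty)>0$ and a neighbourhood
$\mathcal U'$ of $u_\infty$ such that
$\mathcal U'\times\operatorname{supp}\omega\subset\mathcal U$.

We regard $\mathcal N$ and the local factors as functions of $(w,z)$, by
taking $t=(z,y)$. Let $p_0$ be large enough for
Proposition~\ref{prop:fibres}, and so large that
$\prod_{p>p_0}\sigma_p\geq\frac12$ everywhere. Let $\nu=\infty$ or a prime not
exceeding $p_0$. By Proposition~\ref{prop:count}, there is a neighbourhood
$U_\nu$ of $(w(x_\nu),z(x_\nu))$ on which $\sigma_\nu$ is bounded below by a
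positive constant. We may assume that $u\in\mathcal U'$ throughout $U_\infty$.

Proposition~\ref{prop:fibres} now supplies $\gg B^{k+2r-3}\LL^{-|I|}$ integer
zeros $(w,z)$ of $G$, with $u$ prime. For each of them,
Proposition~\ref{prop:count} gives $\mathcal N(u,t)\gg B^{N-\kappa}$ once $B$
is large. Hence each is the image of $\gg B^{N-\kappa}\LL^{-N}$ prime vectors
$x\in B\mathcal U$ under the map $x\mapsto(w(x),z(x))$. These vectors are
zeros of $f$, and different pairs $(w,z)$ give different vectors. Since
\[
 k+2r-\kappa=|I|\qquad\text{and}\qquad N+|I|=n,
\]
their total number is $\gg B^{n-3}\LL^{-n}$. \qed

\begin{thebibliography}{99}

\bibitem{BH} C. Bernert and L. Hochfilzer, \emph{Cubic forms over imaginary
quadratic number fields and pairs of rational cubic forms}, arXiv:2307.10294.

\bibitem{BDLW} J. Br\"udern, R. Dietmann, J. Liu and T. D. Wooley, \emph{A
Birch--Goldbach theorem}, Arch. Math. \textbf{94} (2010), 53--58.

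\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the
primes}, Invent. Math. \textbf{198} (2014), 701--737.

\bibitem{E} T. Ekedahl, \emph{An infinite version of the Chinese remainder
theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{HB} D. R. Heath-Brown, \emph{Cubic forms in 14 variables}, Invent.
Math. \textbf{170} (2007), 199--230.

\bibitem{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, Transl.
Math. Monogr. 13, Amer. Math. Soc., 1965.

\bibitem{KLP} D. Kazhdan, A. Lampert and A. Polishchuk, \emph{Schmidt rank and
singularities}, arXiv:2104.10198.

\bibitem{KP} D. Kazhdan and A. Polishchuk, \emph{Linear subspaces of minimal
codimension in hypersurfaces}, Math. Res. Lett. \textbf{30} (2023).

\bibitem{K} E. Keil, \emph{Translation invariant quadratic forms in dense
sets}, preprint, 2013.

\bibitem{KR} V. V. Kumaraswamy and N. Rome, \emph{On a conjecture of Wooley
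and lower bounds for cubic hypersurfaces}, arXiv preprint, 2024.

\bibitem{L} J. Liu, \emph{Integral points on quadrics with prime coordinates},
Monatsh. Math. \textbf{164} (2011), 439--465.

\bibitem{LZ} J. Liu and L. Zhao, \emph{On forms in prime variables},
arXiv:2105.12956.

\bibitem{S} W. M. Schmidt, \emph{The density of integer points on homogeneous
varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem{W} G. L. Watson, \emph{Non-homogeneous cubic equations}, Proc. London
Math. Soc. (3) \textbf{17} (1967), 271--295.

\bibitem{XY} S. Y. Xiao and S. Yamagishi, \emph{Zeroes of polynomials with
prime inputs and Schmidt's $h$-invariant}, arXiv:1512.01258.

\bibitem{Y} S. Yamagishi, \emph{Prime solutions to polynomial equations in
many variables and differing degrees}, arXiv:1703.03332.

\bibitem{Z} L. Zhao, \emph{The quadratic form in nine prime variables}, Nagoya
Math. J. \textbf{223} (2016), 21--65.

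\end{thebibliography}
\end{document}
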